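# Meagre Ω-equivalence classes and the spectral decomposition of star flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayashi proved that $C^1$ Ω-stable vector fields satisfy Axiom A. We prove that outside the Axiom A fields without cycles, every Ω-equivalence class is meagre. For multi-singular hyperbolic fields we prove a version of this in every $C^r$ topology, $1\le r\le\infty$. We also show that a $C^r$-open and dense set of these fields has finitely many chain recurrence classes. The case $r=1$ gives the spectral decomposition conjecture for generic star flows.

## 1. Introduction

Let $M$ be a closed manifold and $\mathcal X^r$ the space of $C^r$ vector fields on $M$. Write $\Omega(X)$ and $CR(X)$ for the nonwandering and chain recurrent sets. Two fields are *Ω-equivalent* if a homeomorphism between their nonwandering sets maps oriented orbits onto oriented orbits. *CR-equivalence* is defined likewise.

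Let $\mathcal A\subset\mathcal X^1$ be the set of Axiom A fields without cycles. A field is *star* if all singularities and periodic orbits of all $C^1$-nearby fields are hyperbolic.

### Previous results

* Hayashi [H] proved that a field lying in the $C^1$ interior of its Ω-equivalence class satisfies Axiom A. The corrected proof first shows that Axiom A is dense among such fields, and then passes to each of them.
* Gan and Wen [GW] proved that star fields without singularities belong to $\mathcal A$. This fails with singularities. The geometric Lorenz attractors are counterexamples, and they have moduli [GuW].
* Building on Shi, Gan and Wen [SGW], Bonatti and da Luz [BdL] proved that the set $\mathcal M$ of *multi-singular hyperbolic* fields is open and dense among star fields.
* The *spectral decomposition conjecture* ([ZGW]; [PYY2, Conjecture 1]) asks for the remaining part of Axiom A: a generic star field should have finitely many chain classes, the nontrivial ones being homoclinic classes. Pacifico, Yang and Yang [PYY1] proved that for $C^1$-generic star fields the classes of positive entropy are isolated. They left open the singular classes of zero entropy, and proved an ergodic version of the conjecture in [PYY2].
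* A preprint of Rego and Vivas [RV] states that, $C^1$-generically, a nontrivial sectional-hyperbolic class is a homoclinic loop, a union of saddle connections, or robustly a homoclinic class. The Kupka–Smale theorem excludes the first two cases. So that statement, combined with [PYY1], would give another route to the case $r=1$ of Theorem C below. Both works rest on $C^1$ perturbation lemmas, and we use neither main theorem.

### New results

**Theorem A.** *Every Ω-equivalence class in $\mathcal X^1$ is the union of an open subset of $\mathcal A$ and a meagre set. Consequently:*

1. *If the class of $X$ is not meagre, then $X$ is Ω-equivalent to an Axiom A field without cycles.*
2. *$\mathcal A$ is dense in an open set $\mathcal V\subset\mathcal X^1$ if and only if some residual subset of $\mathcal V$ meets only countably many classes.*

Hayashi's density theorem assumes that one class fills an open set. Here countably many classes are allowed, they need only cover a residual subset, and none is assumed to have interior. In (1), $X$ itself need not be hyperbolic, since a weak sink is equivalent to a hyperbolic one.

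Give $\mathcal M^r=\mathcal M\cap\mathcal X^r$ the $C^r$ topology.

**Theorem B.** *Let $1\le r\le\infty$. In each Ω-equivalence class, the fields of $\mathcal M^r$ with non-hyperbolic nonwandering set form a meagre subset of $\mathcal X^r$. The same holds with $CR$ in place of Ω. Moreover, a $C^r$ Ω-stable field in $\mathcal M^r$ has hyperbolic nonwandering set, and a $C^r$ structurally stable field in $\mathcal M^r$ belongs to $\mathcal A$.*

**Theorem C.** *Let $1\le r\le\infty$. Every field in an open and dense subset of $\mathcal M^r$ has finitely many chain classes, and each class either is a singularity or contains a periodic orbit.*

*In particular this holds on a $C^1$-open and dense set of star fields. For a $C^1$-generic star field, $\Omega=CR$ is a finite disjoint union of singularities and homoclinic classes.*

The main tool is a transversality estimate (Proposition 5). In a suitable smooth family $X+aZ$, the approximate itinerary of any separatrix determines $a$ with exponential accuracy.

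Several ideas are borrowed. Lemma 1 uses Shilnikov's boundary value problem. Excluding parameters when the recurrent set is thin goes back to Newhouse, Palis and Takens (see [PT]). Generic fast growth of periodic orbits is Kaloshin's idea [K]. Lemma 4 is a quantitative relative, for two different fields, of the Komuro expansivity proved in [PYYZ]. Lemma 8 is in the spirit of [PYY1].

## 2. Definitions and quoted results

Let $\phi_t$ be the flow of $X$. At a regular point put $N_x=X(x)^\perp$. The linear Poincaré flow $\Psi_t$ is $D\phi_t$ followed by orthogonal projection to $N$.

A field belongs to $\mathcal M$ if its singularities are hyperbolic and every chain class Λ not reduced to a singularity has the following properties.

**(H1)** Over $\Lambda\setminus\mathrm{Sing}$, $\Psi_t$ has a dominated splitting $N^s\oplus N^u$, of constant dimensions $s,u$.

**(H2)** There is $\lambda_0>0$ such that for each compact $K\subset\Lambda\setminus\mathrm{Sing}$ and some constant $C_K$,
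$$\|\Psi_t|N^s(x)\|,\ \|\Psi_{-t}|N^u(\phi_tx)\|\le C_Ke^{-\lambda_0t}\qquad(t\ge0,\ x,\phi_tx\in K).$$

**(H3)** Each singularity $\sigma\in\Lambda$ has an invariant splitting $E^{ss}\oplus E^c\oplus E^{uu}$ of dimensions $s,1,u$. Let $\lambda^c\neq0$ be the eigenvalue on $E^c$. The eigenvalues have real part $<-|\lambda^c|$ on $E^{ss}$ and $>|\lambda^c|$ on $E^{uu}$. If $\lambda^c<0$ then $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$. If $\lambda^c>0$ then $W^{uu}(\sigma)\cap\Lambda=\{\sigma\}$.

This is the definition of [CLYZ], specialised to chain classes. There (H2) is stated outside one isolating neighbourhood of the singularities. This is equivalent, because the points of $K$ leave that neighbourhood in bounded positive or negative time.

The definition is independent of the metric and symmetric under time reversal. By domination, the splitting is continuous and its angle is bounded below. Let $\pi^s,\pi^u$ be the projections onto $N^s,N^u$ associated with $N^s\oplus\mathbb RX\oplus N^u$.

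We use the following known facts.

**(F1)** [BdL, CLYZ] $\mathcal M$ is an open and dense subset of the star fields. For $X\in\mathcal M$, every compact invariant subset of $CR(X)$ without singularities is hyperbolic. A class without singularities is a hyperbolic basic set.

**(F2)** [Co] Chain classes are connected. If $Y_n\to X$, every Hausdorff limit of chain transitive sets of $Y_n$ lies in one class of $X$. There is a continuous function $f$, non-increasing along orbits, that is constant on each class and takes distinct values on distinct classes.

**(F3)** [FS, PS] $X\in\mathcal A$ if and only if $CR(X)$ is hyperbolic. The set $\mathcal A$ is open and its elements are Ω-stable.

**(F4)** ([BC]; see [GY] for flows.) A $C^1$-generic field is Kupka–Smale and has $\Omega=CR$. Each of its classes that contains a periodic orbit is the homoclinic class of that orbit.

**(F5)** (Franks' lemma; see [MSS].) Given a periodic orbit, a $C^1$-small perturbation supported near it, and preserving it, can make its Poincaré map locally equal to any linear map sufficiently close to the original derivative.

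Call a regular point $z\in\Lambda$ a *Pesin point* if there are $C^1$ discs $D^s,D^u\subset\exp_zN_z$ centred at $z$, with tangent spaces $N^s(z),N^u(z)$ there, such that forward orbits of $D^s$ and backward orbits of $D^u$ tend to Λ. This property is invariant under the flow.

**(F6)** (Liao's stable manifold and shadowing theorems; see [GY, §2], [SGW, §5], [PYY1, §2.2].) Let an ergodic measure on Λ be *regular*, that is, give no mass to singularities. Then its support contains a Pesin point that is a limit of periodic points.

Liao's theorems apply because the splitting is dominated and, by (H2) and recurrence, the exponents are negative on $N^s$ and positive on $N^u$. They involve no genericity.

Write $C(\sigma)$ for the class of a hyperbolic singularity and $\sigma_Y$ for its continuation. Local maximality of σ has two elementary consequences.

* Suppose σ is non-isolated in a compact invariant set, or belongs to a Hausdorff limit of periodic orbits. Then that set contains regular orbits of both $W^s(\sigma)$ and $W^u(\sigma)$.
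* If $C(\sigma)=\{\sigma\}$, then by (F2) $C(\sigma_Y)=\{\sigma_Y\}$ for $Y$ near $X$.

In the lemmas and propositions below, $X\in\mathcal M$ and Λ is a class of $X$ not reduced to a singularity.

## 3. Passing a singularity

Take smooth coordinates centred at a singularity $\sigma\in\Lambda$. Put $A=DX(\sigma)$ and $\mu=|\lambda^c|$. Choose the coordinates so that the three spaces in (H3) are orthogonal and, for some $\alpha>\mu$,
$$\langle Av,v\rangle\le-\alpha|v|^2\ \text{ on }E^{ss},\qquad \langle Av,v\rangle\ge\alpha|v|^2\ \text{ on }E^{uu}.$$
We take the Riemannian metric to be Euclidean in these charts. Put $E^{cs}=E^{ss}\oplus E^c$ and $E^{cu}=E^c\oplus E^{uu}$. Let $v^*$ be the component of $v$ in $E^*$, and let $\mathcal C^*=\{v:|v-v^*|\le|v|/4\}$.

Put $\nu=\min(\mu,\alpha-\mu)/10$ and fix $\varepsilon\ll\nu$. Using a cutoff, choose a small closed ball $B_\sigma$ about σ on which every $Y$ that is $C^1$-close to $X$ agrees with a field on the whole Euclidean space satisfying $\|DY-A\|\le\varepsilon$. This extension depends continuously on $Y$.

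Suppose $\lambda^c<0$. Tangent vectors, and differences of two orbits, solve equations $\dot v=(A+R(t))v$ with $\|R\|\le\varepsilon$. Differentiating the norms of the components gives:

**(L1)** The cones $\mathcal C^{uu}$ and $\mathcal C^{cu}$ are forward invariant, and $\mathcal C^{cs}$ is backward invariant. In $\mathcal C^{uu}$, $|v^{uu}|$ grows at rate at least $\alpha-\nu$. In $\mathcal C^{cs}\cap\mathcal C^{cu}$ we have $|v|\le2|v^c|$, and $v^c$ keeps its sign and decays at rate at most $\mu+\nu$.

We also need:

**(L2)** If $|\dot w-Aw|\le\varepsilon|w|+\xi$ on $[0,T]$, with $\xi$ constant, then
$$|w(t)|\le2e^{-\mu t/2}|w^{cs}(0)|+2e^{-\mu(T-t)/2}|w^{uu}(T)|+4\xi/\mu .$$
For a bounded solution on a half-line, the term belonging to the infinite end is omitted.

Indeed, variation of constants gives
$$|w(t)|\le e^{-\mu t}|w^{cs}(0)|+e^{-\mu(T-t)}|w^{uu}(T)|+\int_0^Te^{-\mu|t-t'|}(\varepsilon|w(t')|+\xi)\,dt'.$$
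Convolution with $\varepsilon e^{-\mu|t|}$ multiplies each of $1$ and $e^{\pm\mu t/2}$ by at most $1/2$. Iterating the inequality gives (L2).

For $\lambda^c>0$ the time-reversed statements hold. In both cases, a half-orbit of $X$ that stays in $B_\sigma$ converges to σ.

**Notation.** Given an orbit segment $x:[0,T]\to M$ of $Y$ and an orbit segment $y:[0,T']\to M$ of $Y'$, put
$$w_0=\exp_{x(0)}^{-1}y(0),\quad w_1=\exp_{x(T)}^{-1}y(T'),\quad T^*=\min(T,T'),\quad \xi=\sup_t|(Y'-Y)(y(t))|.$$
For sequences of such pairs we often omit the index $n$.

**Lemma 1.** *Let $Y_n,Y_n'\to X$ in $C^1$. Let $x_n,y_n$ be orbit segments of these fields in $B_\sigma$, with $T_n^*\to\infty$, $x_n(0)\to p$ and $x_n(T_n)\to q$. Assume $X(p)\in\operatorname{int}\mathcal C^c$ if $\lambda^c<0$, and $X(q)\in\operatorname{int}\mathcal C^c$ if $\lambda^c>0$. Then, for a constant $C$ and all large $n$,*
$$|w_0|\le8|w_0^{cs}|+e^{-2\nu T^*}|w_1|+C\xi,\qquad |w_1|\le8|w_1^{cu}|+e^{-2\nu T^*}|w_0|+C\xi .$$

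*Proof.* The statement is symmetric under time reversal, so let $\lambda^c<0$. Work with the extended field $Y$ and its flow $\phi^Y$.

By (L1), the map $\zeta\mapsto\phi^Y_\tau(x(0)^{cs}+\zeta)^{uu}$ expands distances, so it is a diffeomorphism of $E^{uu}$. Hence for each $\tau>0$ there is a unique orbit $z_\tau$ with
$$z_\tau(0)^{cs}=x(0)^{cs},\qquad z_\tau(\tau)^{uu}=x(T)^{uu}.$$
We have $z_T=x$, and by (L2) the segments $z_\tau[0,\tau]$ are uniformly bounded.

The endpoints $P(\tau)=z_\tau(0)$ and $Q(\tau)=z_\tau(\tau)$ are $C^1$ in τ by the implicit function theorem. They satisfy $P'\in E^{uu}$, $Q'\in E^{cs}$ and
$$Q'=D\phi^Y_\tau P'+Y(Q)=D\phi^Y_\tau\,(P'+Y(P)).$$
The $uu$-component of the first equality gives $|P'|\le Ce^{-(\alpha-\nu)\tau}$. Therefore $P'+Y(P)\to X(p)$ as $n\to\infty$, uniformly for τ between $T$ and $T'$.

For these τ, the vector $D\phi^Y_t(P'+Y(P))$, $0\le t\le\tau$, starts in $\mathcal C^{cu}$ and ends in $\mathcal C^{cs}$. So it lies in both cones throughout. By (L1), $(Q')^c$ has the sign of $X(p)^c$, and
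$$|Q'|\le2|(Q')^c|,\qquad |(Q')^c|\ge C^{-1}e^{-(\mu+\nu)\tau}.$$
Put $k=e^{-4\nu T^*}$, $\Delta P=P(T')-P(T)$ and $\Delta Q=Q(T')-Q(T)$. Since the sign is constant, integration gives, for large $n$,
$$|\Delta Q|\le2|\Delta Q^c|,\qquad|\Delta P|\le k|\Delta Q|.$$

Now let $w=y-z_{T'}$. Then $w_0=w(0)+\Delta P$ and $w_1=w(T')+\Delta Q$. In particular $w(0)^{cs}=w_0^{cs}$ and $w(T')^{uu}=w_1^{uu}$. By (L2),
$$|w(0)|\le2|w_0^{cs}|+k|w_1|+C\xi,\qquad|w(T')|\le k|w_0|+2|w_1^{uu}|+C\xi.$$
Consequently
$$|w_1|\le2|w_1^c|+3|w(T')|\le8|w_1^{cu}|+3k|w_0|+C\xi,$$
$$|w_0|\le|w(0)|+k(|w_1|+|w(T')|)\le2|w_0^{cs}|+4k|w_1|+k^2|w_0|+C\xi.$$
The lemma follows. ∎

If $T=T'=\infty$, then (L2) directly gives $|w_0|\le2|w_0^{cs}|+C\xi$, for either sign of $\lambda^c$.

**Lemma 2.** *Let $p\in\Lambda\cap W^s(\sigma)$ be regular.*

1. *If $v\in T_pM$ and $\pi^uv\ne0$, the direction of $D\phi_tv$ tends to $E^{uu}$ as $t\to+\infty$.*
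2. *If $\lambda^c<0$, the direction of $X(\phi_tp)$ tends to $E^c$.*
3. *$N^s(p)\oplus\mathbb RX(p)\to E^{cs}$ as $p\to\sigma$ in $\Lambda\cap W^s_{loc}(\sigma)$.*

*The time-reversed statements hold on $W^u(\sigma)$.*

*Proof.* Along the forward orbit of $p$, the matrix of the variational equation tends to $A$. By the standard persistence of exponential dichotomies, there is an $(s+1)$-dimensional space $F_p$ such that $D\phi_tF_p\to E^{cs}$, while the direction of every vector outside $F_p$ tends to $E^{uu}$. Also $F_p$ is close to $E^{cs}$ when the whole forward orbit is close to σ. Since $X(\phi_tp)\to0$, we have $X(p)\in F_p$.

Under $\Psi_t$, vectors of $F_p\cap N_p$ grow at rate at most $\mu+\nu$. The other vectors of $N_p$ grow at rate at least $\alpha-\nu$, because their images make an angle with $X$ that is bounded below.

Suppose the $s$-dimensional spaces $F_p\cap N_p$ and $N^s(p)$ differ. Then some vector of $N^s(p)$ grows faster than some vector outside $N^s(p)$, contradicting (H1). So $F_p=N^s(p)\oplus\mathbb RX(p)$, which proves (1) and (3).

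For (2), use the dichotomy for $E^{ss}\oplus E^{cu}$. If the direction of $X(\phi_tp)$ tended to $E^{ss}$, the orbit would converge at the strong stable rate. Then $p\in W^{ss}(\sigma)$, contrary to (H3). So the direction tends to $E^{cu}$, and hence to $E^{cu}\cap E^{cs}=E^c$. ∎

## 4. Blocks

Fix $b>0$ smaller than a tenth of the radius of every $B_\sigma$. Section 5 imposes one more smallness condition on $b$. Let $V$ be the union of the open balls of radius $b/4$ about the singularities of Λ, and put $K=M\setminus V$.

Extend the splitting $N=N^s\oplus N^u$ continuously to a neighbourhood of $\Lambda\cap K$. Fix $0<\lambda<\lambda_0$ with $\lambda\le\nu$ at every singularity of Λ. For a pair of segments put $\kappa=e^{-\lambda T^*}$.

Given $L>0$, a *block* is an orbit segment $x[0,T]$ with
$$x(0)\in K,\qquad T=\inf\{t\ge L:x(t)\in K\}\in[L,\infty].$$
A forward orbit starting in $K$ splits into blocks at *cut times* $0=t_0<t_1<\cdots$. There may be an infinite last block. If $x(t)\in K$, then $t\in[t_i,t_i+L)$ for some $i$.

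Consider segments $x_n[0,T_n]$ of fields $Y_n\to X$, with $x_n(0)\to p\in\Lambda\cap K$. We say that they have *limit*

* **(I)** $(p,T)$, if $T_n\to T\in[L,\infty)$ and $\phi_Tp\in K$;
* **(II)** $(p,\sigma,q)$, if the $T_n$ are finite and tend to ∞, $x_n[L,T_n]\subset B_\sigma$, and $x_n(T_n)\to q\in\Lambda\cap K$;
* **(III)** $(p,\sigma)$, if $T_n=\infty$ and $x_n[L,\infty)\subset B_\sigma$.

In (II) and (III) we have $p\in W^s(\sigma)$, and in (II) also $q\in W^u(\sigma)$. Any sequence of blocks of fields $Y_n\to X$, lying in neighbourhoods that shrink to Λ, has a subsequence with a limit.

We shall prove the inequalities
$$|\pi^uw_0|\le\eta|w_0|+\eta\kappa|w_1|+C\xi,\qquad|\pi^sw_1|\le\eta|w_1|+\eta\kappa|w_0|+C\xi.\tag{1}$$
For infinite segments we set $\kappa=0$ and $w_1=0$, so that only the first inequality has content.

**Lemma 3.** *Given $\eta>0$, the following holds for all large $L$. Let $x_n,y_n$ be segments of $Y_n,Y_n'\to X$ with the same limit, and let $C_n\to\infty$. Then (1) holds with $C=C_n$ for all large $n$.*

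*Proof.* In case (I), the $C^1$ convergence of the flows and Gronwall's inequality give
$$w_1=D\phi_Tw_0+(T_n'-T_n)X(\phi_Tp)+o(|w_0|+|T_n'-T_n|)+O(\xi).$$
Hence $|T_n'-T_n|=O(|w_0|+|w_1|+\xi)$, and
$$\pi^*w_1=\Psi_T\pi^*w_0+o(|w_0|+|w_1|)+O(\xi)\qquad(*=s,u).$$
Since $T\ge L$ and $\lambda<\lambda_0$, (H2) gives (1) when $L$ is large.

In cases (II) and (III), suppose the first inequality fails along a subsequence. Then $w_0\ne0$, $\xi=o(|w_0|)$ and $\kappa|w_1|=O(|w_0|)$. We may assume $w_0/|w_0|\to v$, where $|\pi^uv|\ge\eta$.

Fix a large $\ell\ge L$ and remove time ℓ from each finite end of both segments. The new initial displacement is $|w_0|(D\phi_\ell v+o(1))$. The new final displacement is $O(|w_1|+\xi)$.

By Lemma 2(2) and its time reversal, Lemma 1 applies to the shortened segments. In case (III) use the remark after Lemma 1 instead. Divide by $|w_0|$ and let $n\to\infty$. Since $\lambda<2\nu$, we obtain
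$$|D\phi_\ell v|\le8|(D\phi_\ell v)^{cs}|$$
for all large ℓ. This contradicts Lemma 2(1).

The second inequality is proved in the same way, working backwards from $q$. ∎

Let θ be an increasing homeomorphism of $\mathbb R$. We say that $y$ *δ-shadows* $x$ on an interval if $d(x(t),y(\theta(t)))\le\delta$ there.

Suppose this holds on a block near Λ, with δ small and both fields near $X$. At each finite endpoint $t$ there is a unique time $\tau(t)=\theta(t)+O(\delta)$ with $\exp_{x(t)}^{-1}y(\tau(t))\in N_{x(t)}$. We call $y[\tau(0),\tau(T)]$ the *companion* of the block, with $\tau(\infty)=\infty$. It lies within $O(\delta)$ of the block.

**Lemma 4.** *Fix η and $L$ as in Lemma 3. There are $C,\delta>0$ and neighbourhoods $U\supset\Lambda$ and $\mathcal U\ni X$ such that (1) holds for every block in $U$ and every δ-shadowing companion, whenever both fields lie in $\mathcal U$.*

*Given $R\ge L$, after shrinking $\delta,U,\mathcal U$ we also have $T^*\ge\frac12\min(T,R)$.*

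*Proof.* Take counterexamples with $C=n$, $\delta\to0$, and $U,\mathcal U$ shrinking to $\Lambda,X$. We may assume the blocks have a limit, with initial point $p$.

We claim that $\theta_n(t)-\theta_n(0)-t\to0$ uniformly on bounded parts of the blocks. If not, then for every small $\rho>0$ this expression equals $\pm\rho$ at bounded times along a subsequence. In the limit, $\phi_tp=\phi_{t\pm\rho}p$ for some $t$. This is impossible for small ρ, because $p$ is regular.

The claim gives the bound on $T^*$. Together with the shadowing, it also shows that the companions have the same limit as the blocks. Lemma 3 now gives a contradiction. ∎

## 5. Transversality

A *separatrix* of $\sigma_Y$ is a regular orbit in $W^u(\sigma_Y)$ if $\lambda^c<0$, and a regular orbit in $W^s(\sigma_Y)$ if $\lambda^c>0$. Reversing time if necessary, we take $\lambda^c<0$ in this section.

Write $W^u_{loc}(\sigma_Y)$ as a graph over $\{|x^{uu}|\le b\}$. It is backward invariant and lies in the ball of radius $2b$. Let $S_Y\subset K$ be its boundary. We parametrise each separatrix so that $x(0)\in S_Y$.

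**Proposition 5.** *There are $Z\in\mathcal X^\infty$, constants $c_0,\delta,L>0$, and neighbourhoods $U\supset\Lambda$ and $\mathcal U\ni X$ with the following property. Let $Y,Y'\in\mathcal U$ satisfy*
$$Y'=Y+aZ+W,\qquad\|W\|_{C^0}\le c_0|a|.$$
*Let $x\subset U$ be a separatrix of $\sigma_Y$. Let $y$ be an orbit of $Y'$ with $y(-\infty,\theta(0)]\subset B_\sigma$.*

1. *If $y$ δ-shadows $x$ on $[0,\infty)$, then $a=0$.*
2. *If $y$ δ-shadows $x$ on $[0,t]$ with $\theta=\mathrm{id}$, and $x(t)\in K$, then $|a|\le e^{-\lambda(t-L)/2}$.*

*Proof.* **Step 1: the direction of perturbation.** Let $e_c$ be a unit vector in $E^c$. Put $\beta(x)=\beta_0(|x^{uu}|/b)$, where $\beta_0\ge0$ is smooth, is supported in $(1/3,2/3)$ and has maximum 1. For $q\in S_X$ define
$$m(q)=\int_{-\infty}^0\beta(\phi_tq)\,D\phi_{-t}(\phi_tq)e_c\,dt.$$

On $W^u_{loc}(\sigma)$, the time derivative of $\log|x^{uu}|$ lies between two positive constants. So the integrand is supported in a time interval bounded independently of $b$. As $b\to0$ we get, uniformly in $q$, that $m(q)=m_0(q)e_c+o(1)$ with $m_0$ bounded away from 0 and ∞. Thus
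$$G_q:=T_qW^u(\sigma)\oplus\mathbb Rm(q)\longrightarrow E^{cu}.$$

For $q\in S_X\cap\Lambda$, Lemma 2(3) shows that $N^u(q)\oplus\mathbb RX(q)$ also tends to $E^{cu}$. Its angle with $N^s(q)$ is bounded below. So we can fix $b$ small enough that $G_q\cap N^s(q)=0$ for all these $q$.

By compactness there is $c>0$ such that for $q\in S_X\cap\Lambda$, $v\in N_q$ and $\bar a\in\mathbb R$,
$$v-\bar a\,m(q)\in T_qW^u(\sigma)\quad\Longrightarrow\quad|\pi^uv|\ge2c(|v|+|\bar a|).\tag{2}$$
Indeed, under the hypothesis of (2), $\pi^uv=0$ forces $v\in G_q\cap N^s(q)=0$, and then $\bar a=0$.

**Step 2: constants.** Make the following choices in order.

* Put $\eta=\min(c/2,1/6)$.
* Choose $L$ as in Lemma 3 with $e^{-\lambda L/2}\le1/2$.
* Take $C$ from Lemma 4 and put $C'=\max(6C,2C/c)$.
* Choose $R\ge L$ with $4C'e^{-\lambda R/2}\le1/4$.

The compact set $D=W^u_{loc}(\sigma)\cap\{b/3\le|x^{uu}|\le2b/3\}$ is disjoint from $\overline V$. It is also disjoint from the forward orbit of $S_X$, because backward orbits of points of $D$ stay in $\{|x^{uu}|\le2b/3\}$.

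Choose a smooth function χ, with $0\le\chi\le1$ and $\chi=1$ on $D$, whose support lies in $B_\sigma$ and is disjoint from
$$\overline V\cup\phi_{[0,R+L]}(S_X).\tag{3}$$
Set $Z=\chi\beta e_c$. Then $\|Z\|_{C^0}=1$, and $Z=\beta e_c$ on $W^u_{loc}(\sigma)$.

Take $c_0\le\min(1/2,1/(8C'))$. We will shrink $c_0,\delta,U,\mathcal U$ further, which does not affect $C$. Since $|a|\le2\|Y'-Y\|_{C^0}$, we may assume $|a|\le1$.

**Step 3: the initial displacement.** Let $w_i\in N_{x(t_i)}$ be the displacement of $y$ at the cut time $t_i$. We claim that, after shrinking,
$$|\pi^uw_0|\ge c(|w_0|+|a|).\tag{4}$$

Otherwise take counterexamples with $Y,Y'\to X$, $\delta\to0$, $c_0\to0$ and $x(0)\to q\in S_X\cap\Lambda$. For $t\le0$ put $w(t)=y(\tau(0)+t)-x(t)$. By (L2), $\sup|w|=O(|w_0|+|a|)$.

Divide $w$ and $a$ by $|w_0|+|a|$ and apply the Arzelà–Ascoli theorem. We obtain a bounded solution on $(-\infty,0]$ of
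$$\dot v=DX(\phi_tq)v+\bar aZ(\phi_tq),$$
with $v(0)\in N_q$, $|v(0)|+|\bar a|=1$ and $|\pi^uv(0)|\le c$.

Bounded solutions of the homogeneous equation are tangent to $W^u(\sigma)$. Hence $v(0)-\bar am(q)\in T_qW^u(\sigma)$, contradicting (2).

**Step 4: propagation.** Suppose $y$ shadows the first $n\ge1$ blocks of $x$. Let $\kappa_i,\xi_i$ be the quantities attached to the block $[t_i,t_{i+1}]$, and put $\Xi_i=\max_{j\le i}\xi_j$. By Lemma 4, $\kappa_i\le1/2$.

From (1) and (4),
$$|w_0|+|a|\le\kappa_0|w_1|+C'\Xi_0.\tag{5}$$
We prove by induction that $|w_i|\le\kappa_i|w_{i+1}|+C'\Xi_i$ for $i<n$. Apply (1) to the two blocks adjacent to $t_i$, and then use the induction hypothesis:
$$\begin{aligned}|w_i|\le|\pi^uw_i|+|\pi^sw_i|&\le2\eta|w_i|+\eta|w_{i-1}|+\eta\kappa_i|w_{i+1}|+2C\Xi_i\\&\le3\eta|w_i|+\eta\kappa_i|w_{i+1}|+(2C+\eta C')\Xi_i.\end{aligned}$$
Since $\eta\le1/6$ and $C'\ge6C$, this completes the induction. Substituting repeatedly in (5) gives
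$$|a|\le\kappa_0\cdots\kappa_{n-1}|w_n|+C'\sum_{i<n}\kappa_0\cdots\kappa_{i-1}\Xi_i.\tag{6}$$

If $t_i\le R$, the companions of blocks $0,\dots,i$ lie close to the set (3). They therefore miss the support of $Z$, and $\Xi_i\le c_0|a|$.

In all cases $\Xi_i\le2|a|$. If $j$ is the first index with $t_j>R$, then Lemma 4 gives $\kappa_0\cdots\kappa_{j-1}\le e^{-\lambda R/2}$. So the last term of (6) is at most
$$C'(2c_0+4e^{-\lambda R/2})|a|\le|a|/2.$$
Since $|w_n|\le1/2$ for small δ, we conclude that
$$|a|\le\kappa_0\cdots\kappa_{n-1}.$$

In assertion 1, either $n$ can be taken arbitrarily large, or the last block is infinite and has $\kappa=0$. Hence $a=0$.

In assertion 2, the durations of a block and its companion differ by $O(\delta)$. So $\kappa_i\le e^{-\lambda(t_{i+1}-t_i)/2}$. Apply the bound at the last cut time $t_n\le t$, which exceeds $t-L$. If $n=0$, use $|a|\le1$. ∎

## 6. Proofs of Theorems B and A

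### Proof of Theorem B

We treat Ω; the proof for $CR$ is identical. By (F1), for $Y\in\mathcal M$ the set $\Omega(Y)$ is non-hyperbolic exactly when some singularity is non-isolated in it. This last property is invariant under Ω-equivalence.

Let $X_0\in\mathcal M^r$ have such a singularity $\sigma_0$. Let $\mathcal E$ be the set of $Y\in\mathcal M^r$ that are Ω-equivalent to $X_0$. We must show that $\mathcal E$ is meagre. For each $Y\in\mathcal E$ choose an equivalence $h_Y:\Omega(X_0)\to\Omega(Y)$.

By second countability it suffices to work in a small neighbourhood of a given $X\in\mathcal M^r$. We may also restrict to those $Y$ with $h_Y(\sigma_0)=\sigma_Y$, for one singularity σ of $X$. Then $C(\sigma_Y)\ne\{\sigma_Y\}$, so $\Lambda=C(\sigma)$ is not reduced to σ. Reversing time if necessary, assume $\lambda^c<0$. Apply Proposition 5, and shrink $\mathcal U$ so that $C(\sigma_Y)\subset U$ for $Y\in\mathcal U$.

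Fix a regular orbit in $W^u(\sigma_0)\cap\Omega(X_0)$. Its image under $h_Y$ is a separatrix of $\sigma_Y$ contained in $C(\sigma_Y)$.

The space of continuous maps $\Omega(X_0)\to M$ is separable. So our set of fields is a countable union of sets $\mathcal E_j$, in each of which the maps $h_Y$ are pairwise uniformly δ-close.

For $Y,Y'\in\mathcal E_j$, the two separatrices δ-shadow each other on all of $\mathbb R$. In particular the hypothesis on the past of $y$ in Proposition 5 holds. By assertion 1 of that proposition, $Y'-Y$ does not belong to
$$\{aZ+W:\ a\ne0,\ \|W\|_{C^0}<c_0|a|\}.$$
This cone is $C^r$-open and has 0 in its closure. Hence $\mathcal E_j$ is not dense in any neighbourhood of any of its points, so it is nowhere dense. Thus $\mathcal E$ is meagre.

In particular $\mathcal E$ is not a neighbourhood of $X_0$, so $X_0$ is not $C^r$ Ω-stable. Finally, a topological equivalence restricts to a CR-equivalence. The assertion on structural stability therefore follows from the $CR$ version and (F3). ∎

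### Proof of Theorem A

Let $\mathcal E$ be an Ω-equivalence class. By (F3), $\mathcal E\cap\mathcal A$ is open. By Theorem B, (F3) and (F4), $(\mathcal E\cap\mathcal M)\setminus\mathcal A$ is meagre.

Let $\mathcal N$ be the complement of the closure of the star fields. By (F1), $\mathcal M\cup\mathcal N$ is open and dense. It remains to show that $\mathcal E\cap\mathcal N$ is meagre. We may assume that $\mathcal E$ contains a Kupka–Smale field $X_0$, since otherwise $\mathcal E$ is meagre.

Choose small disjoint closed isolating balls about the singularities of $X_0$. There is $\epsilon>0$ such that every orbit arc of diameter at most ε either lies in one of these balls or has duration at most 1. Let $G(k)$ be the number of periodic orbits of $X_0$ that can be cut into $k$ arcs of diameter at most ε.

*Claim: $G(k)$ is finite.* Otherwise take a sequence of distinct such orbits for which the endpoints of the $k$ arcs converge, and their durations converge in $[0,\infty]$.

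If all the limiting durations are finite, the orbits converge to a singularity or a periodic orbit. This contradicts its hyperbolicity.

Otherwise each arc of unbounded duration lies, along a subsequence, in the ball about one singularity σ. Its initial point converges to a point of $W^s(\sigma)$ and its final point to a point of $W^u(\sigma)$. The piece between two successive long arcs therefore converges to an orbit segment in some $W^u(\sigma)\cap W^s(\sigma')$.

Either this segment is the point $\sigma=\sigma'$, or it is regular. In the second case transversality gives $\dim W^u(\sigma)>\dim W^u(\sigma')$. Going once around the periodic orbit shows that the second case never occurs. So the periodic orbits eventually lie in one isolating ball, which is impossible. This proves the claim.

Let $Y\in\mathcal E$. The equivalence $\Omega(Y)\to\Omega(X_0)$ is uniformly continuous. So it maps each periodic orbit of period less than $n$ to an orbit counted by $G(C_Yn)$, where $C_Y$ is an integer independent of $n$. Hence for all large $n$, the field $Y$ has at most $G(n^2)$ periodic orbits of period less than $n$.

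Let $\mathcal G_k$ be the set of fields that have, for some $n\ge k$, more than $G(n^2)$ hyperbolic periodic orbits of period less than $n$. Each $\mathcal G_k$ is open, and $\mathcal E$ is disjoint from $\bigcap_k\mathcal G_k$. It suffices to show that $\mathcal G_k$ is dense in $\mathcal N$.

Hyperbolicity of all singularities is an open and dense condition. So every nonempty open subset of $\mathcal N$ contains a field with a non-hyperbolic periodic orbit. By (F5), perturb it so that its Poincaré map is locally linear, with a root of unity as an eigenvalue. For some $n\ge k$ there are now infinitely many periodic orbits of period less than $n$. By (F5) again, make $G(n^2)+1$ of them hyperbolic. This proves density, and with it the main assertion and (1).

For (2), if a residual subset of $\mathcal V$ meets only countably many classes, then $\mathcal V\setminus\mathcal A$ is meagre. Conversely, by (F3) and separability, the open set $\mathcal A$ meets only countably many classes. ∎

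## 7. Removing separatrices near a set of zero entropy

**Proposition 6.** *Let $\Gamma\subset\Lambda$ be compact and invariant, with zero topological entropy. There are a compact neighbourhood $U'$ of Γ and an open $C^1$ neighbourhood $\mathcal U'$ of $X$ such that the set*
$$\mathcal B=\{Y\in\mathcal U':\ \text{for some singularity }\sigma\in\Lambda,\text{ a separatrix of }\sigma_Y\text{ lies in }U'\}$$
*is closed in $\mathcal U'$, and $\mathcal B\cap\mathcal X^r$ is nowhere dense in $\mathcal X^r$ for every $1\le r\le\infty$.*

*Proof.* It suffices to treat one σ, and we may assume $\lambda^c<0$. Closedness follows from the compactness of $U'$ and the continuity of $S_Y$.

Take $Z,\delta,U,\mathcal U$ from Proposition 5. Since the entropy is zero, there are a time $J>0$ and a $(J,\delta/4)$-spanning set $Q\subset\Gamma$ with $\#Q\le e^{\lambda J/4}$. Choose $U'\subset U$ and $\mathcal U'\subset\mathcal U$ so small that every orbit of a field in $\mathcal U'$ starting in $U'$ stays, during $[0,J]$, within $\delta/2$ of the $X$-orbit of some point of $Q$.

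Fix $Y$. We show that $I=\{a:Y+aZ\in\mathcal B\}$ has Lebesgue measure zero. Since $Z$ is smooth, this proves the proposition.

For each $a\in I$ choose a separatrix $x_a\subset U'$ of $Y+aZ$. Code each piece $x_a[iJ,(i+1)J]$ by a point of $Q$ as above.

Let $I_n$ be the set of $a\in I$ such that $x_a$ meets $K$ during $[(n-1)J,nJ]$. If $a,a'\in I_n$ have the same first $n$ symbols, then $x_a$ and $x_{a'}$ are δ-close on $[0,nJ]$. Proposition 5(2) gives $|a-a'|\le Ce^{-\lambda nJ/2}$.

There are at most $e^{\lambda nJ/4}$ words of length $n$. So $I_n$ has outer measure at most $Ce^{-\lambda nJ/4}$. By the Borel–Cantelli lemma, the parameters belonging to infinitely many $I_n$ form a null set.

For every other $a\in I$, the orbit $x_a$ eventually stays in $V$, so it converges to a singularity. The continuous curves $[0,\infty)\to M$ that have a limit form a separable space in the uniform metric. By Proposition 5(1), the curves $x_a$ are pairwise more than δ apart. Hence there are only countably many such parameters. ∎

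## 8. Proof of Theorem C

We first show that other classes can accumulate on Λ only along a set of zero entropy. This involves no perturbation. Take $\eta=1/100$ and $L$ as in Lemma 3.

A *ρ-graph* at a point $x$ near $\Lambda\cap K$ is the image under $\exp_x$ of the graph of a 1-Lipschitz map $g$ from the closed ρ-ball of $N^u(x)$ to $N^s(x)$, with $g(0)=0$.

**Lemma 7.** *There are $\rho_0>0$ and a neighbourhood $U$ of Λ with the following property. Let $x[0,T]\subset U$ be a finite block of $X$, and let $D$ be a ρ-graph at $x(0)$ with $\rho\le\rho_0$. If $D$ meets the stable manifold of no singularity of Λ, then its forward orbit contains a $2\rho$-graph at $x(T)$.*

*Proof.* Otherwise take counterexamples with $\rho\to0$ whose blocks have a limit of type (I) or (II). Let Σ be the exponential image of the open $5\rho$-ball in $N_{x(T)}$. Let $G\subset D$ be the set of points whose orbit meets Σ at a time $T'$ such that:

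* in case (I), $T'$ is within a fixed small distance of $T$;
* in case (II), $T'>L$ and the orbit stays in $B_\sigma$ during $[L,T']$.

Let $\Pi:G\to\Sigma$ be the hitting map. We claim that, far enough along the sequence, $G$ is open in $D$ and Π is well defined, continuous and proper. We also claim that all these segments have the same limit as the blocks. In case (I) this is clear. In case (II) we argue as follows.

* The orbit of $q$ leaves $B_\sigma$ and is not periodic, so the hit is unique.
* The forward orbit of $\phi_Lp$ stays in $B_\sigma$ and hence misses $q$. So $T'\to\infty$ uniformly along the sequence.
* By (L2), the segments stay in the interior of $B_\sigma$ during $[L,T']$. This gives openness and continuity.
* For a fixed block, let points of $G$ converge in $D$ while their images converge in Σ. Their hitting times are bounded, since otherwise the limit would lie in $W^s(\sigma)$. So the limit belongs to $G$. This gives properness.

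In exponential coordinates, let $d_0$ be the difference of two points of $G$, and $d_1$ the difference of their images. Lemma 3 with $\xi=0$ shows that eventually, for all such pairs,
$$|\pi^ud_0|,\ |\pi^sd_1|\le2\eta(|d_0|+|d_1|).$$
The factor 2 absorbs the change of base point. Since $|d_0|\le2|\pi^ud_0|$, we get $|d_0|\le|d_1|/24$. It follows that
$$|\pi^sd_1|\le|\pi^ud_1|,\qquad|\pi^ud_1|\ge3|\pi^ud_0|.$$

Regard $F=\pi^u\circ\Pi$ as a map defined on a relatively open subset of the closed ρ-ball of $N^u(x(0))$. It maps 0 to 0 and expands distances by at least 3.

Let $O$ be the open $2.4\rho$-ball of $N^u(x(T))$. Points that $F$ maps into $O$ have norm at most $0.8\rho$, and their Π-images have norm at most $4.8\rho$. So the part of the image of $F$ lying in $O$ is open by invariance of domain, and closed in $O$ by properness. It is therefore all of $O$.

Thus $\Pi(G)$ contains a $2\rho$-graph, a contradiction. ∎

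**Lemma 8.** *Let $z\in\Lambda$ be a Pesin point. Every periodic orbit of $X$ passing sufficiently close to $z$ is contained in Λ.*

*Proof.* Suppose periodic orbits $\gamma_n\not\subset\Lambda$ satisfy $d(z,\gamma_n)\to0$. By (F2), they eventually lie in every neighbourhood of Λ. Moving $z$ along its orbit, assume $z\in\operatorname{int}K$.

Let $f$ be the function in (F2). After passing to a subsequence and possibly reversing time, $f(\gamma_n)<f(\Lambda)$. The open set $O=\{f<f(\Lambda)\}$ is forward invariant and contains $\gamma_n$. It contains no point whose forward orbit tends to Λ.

Cut the forward orbit of a point of $\gamma_n\cap K$ into blocks, which are all finite. A sufficiently small graph at the first cut point lies in $O$. By Lemma 7, $O$ contains a $\rho_0$-graph at every sufficiently late cut point.

Each passage of $\gamma_n$ near $z$ follows a cut time by less than $L$. So along a subsequence we obtain $\rho_0$-graphs in $O$ centred at points $x_n\to z'=\phi_{-t}z$, where $0\le t\le L$.

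The point $z'$ is a Pesin point. Project its stable disc along the flow to $\exp N_{x_n}$. The projection contains a $\frac12$-Lipschitz graph over a ball of fixed radius in $N^s(x_n)$, passing at distance $o(1)$ from $x_n$. By the contraction principle, it meets the $\rho_0$-graph for large $n$.

The intersection point lies in $O$ and its forward orbit tends to Λ. This is a contradiction. ∎

Lemma 8, (F6) and the variational principle give:

**Corollary 9.** *If Λ has positive entropy, it contains a periodic orbit.*

*Suppose every point of a compact invariant set $\Gamma\subset\Lambda$ is a limit of periodic points outside Λ. Then Γ carries no regular ergodic measure. Hence Γ has zero entropy, and contains a singularity if it is nonempty.*

### End of the proof

For $Y\in\mathcal M^r$, let $H(Y)$ be the closure of the union of the classes without singularities. By (F1) and (F2), each such class is a basic set whose continuation is again a class. So $H$ is lower semicontinuous. The locally defined maps $Y\mapsto C(\sigma_Y)$ are upper semicontinuous.

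Hence there is a residual set $\mathcal R\subset\mathcal M^r$ at whose points all these maps are continuous. Let $X\in\mathcal R$.

**(a) Every class of $X$ either is a singularity or contains a periodic orbit.**

By (F1), we need only consider $\Lambda=C(\sigma)\neq\{\sigma\}$. Suppose it has zero entropy, and apply Proposition 6 with $\Gamma=\Lambda$.

For all $Y$ that are $C^r$-close to $X$, continuity gives $\{\sigma_Y\}\ne C(\sigma_Y)\subset U'$. So $C(\sigma_Y)$ contains a separatrix, and $Y\in\mathcal B$. This contradicts the nowhere density of $\mathcal B$. Hence Λ has positive entropy, and Corollary 9 applies.

**(b) $X$ lies in the closure of an open set of fields with finitely many classes.**

For each class $\Lambda=C(\sigma)\ne\{\sigma\}$, put $\Gamma=H(X)\cap\Lambda$. Periodic points are dense in basic sets, so Γ has zero entropy by Corollary 9. Take $U'$ and $\mathcal B$ from Proposition 6; both can be taken empty if Γ is empty. Since $X\in\mathcal R$, for $Y$ near $X$ and every singularity $\sigma\in\Lambda$,
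$$H(Y)\cap C(\sigma_Y)\subset U'.\tag{7}$$

Let $Y$ be near $X$ and outside these finitely many closed nowhere dense sets $\mathcal B$. Suppose $Y$ has infinitely many classes. Choose periodic orbits in distinct classes without singularities, converging to a compact invariant set $\Delta\subset H(Y)$.

The set Δ lies in one class of $Y$. By local maximality, that class is not a single singularity. Corollary 9, applied to $Y$, shows that Δ contains a singularity $\sigma_Y$. Since $C(\sigma_Y)\ne\{\sigma_Y\}$, we also have $C(\sigma)\ne\{\sigma\}$.

As a limit of periodic orbits, Δ contains a separatrix of $\sigma_Y$. By (7) this separatrix lies in $U'$. So $Y\in\mathcal B$, a contradiction.

**(c) Conclusion.**

By (b), the number of classes is finite on an open and dense subset of $\mathcal M^r$.

Every class contains a hyperbolic singularity or periodic orbit. By (F2), continuations of such orbits from distinct classes remain in distinct classes. So the number of classes is lower semicontinuous. By Baire's theorem it is finite and locally constant on an open and dense set $\mathcal O$.

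Let $X\in\mathcal O\cap\mathcal R$. By (a), we can choose in each class either a periodic orbit or the singularity to which the class reduces. For nearby $Y$, the continuations of these orbits lie in distinct classes. By counting, they account for all classes of $Y$. Classes reduced to a singularity remain so.

Hence the first assertion of Theorem C holds on a neighbourhood of each point of the dense set $\mathcal O\cap\mathcal R$. The assertions about star fields follow by taking $r=1$ and using (F1) and (F4). ∎
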